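\documentclass[a4paper]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BH}{\mathbb{H}}
\newcommand{\CS}{\mathcal{S}}\newcommand{\CP}{\mathcal{P}}
\newcommand{\CJ}{\mathcal{J}}\newcommand{\CL}{\mathcal{L}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Speh}{\mathrm{Speh}}\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Mat}{\mathrm{M}}\newcommand{\Ht}{\mathsf{H}}
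\newcommand{\ord}{\operatorname{ord}}\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ba}{\mathbf{a}}\newcommand{\bb}{\mathbf{b}}
\newcommand{\bp}{\mathbf{p}}\newcommand{\one}{\mathbf{1}}
\newcommand{\bs}{\backslash}\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Shalika periods and linear periods on inner forms of $\GL_{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $D$ be a central division algebra over a number field and $\pi$ a cuspidal automorphic representation of $\GL_{2m}(D)(\BA)$ with trivial central character. We give a necessary and sufficient condition for $\pi$ to have a Shalika period. There is no local hypothesis, and the Jacquet-Langlands transfer of $\pi$ need not be cuspidal. This proves the conjecture of Jacquet and Martin and identifies the exact obstruction to its converse. We also show that $\pi$ has a linear period if and only if it has a Shalika period and $L(\frac12,\pi)\neq0$. The main local result computes the order of the pole of an intertwining period for every irreducible unitary representation.
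\end{abstract}

\section{Introduction}

\paragraph{Goal of this article}
Fix a number field $k$, with adele ring $\BA$, and a central division algebra $D$ over $k$ of index $d$. Write $G_n=\GL_n(D)$, $Z$ for its center, and $H_{2n}=G_n\times G_n$ for the block diagonal subgroup of $G_{2n}$. Let $\pi$ be an irreducible cuspidal automorphic representation of $G_{2m}(\BA)$ with trivial central character. Its \emph{Shalika period} and its \emph{linear period} are the linear forms
$$\CS(\varphi)=\int_{Z(\BA)G_m(k)\bs G_m(\BA)}\int_{\Mat_m(D)\bs\Mat_m(D_\BA)}
\varphi\left(\sm1x01\sm g00g\right)\psi(-\tr\,x)\,dx\,dg,$$
$$\CP(\varphi)=\int_{Z(\BA)H_{2m}(k)\bs H_{2m}(\BA)}\varphi(h)\,dh.$$
Here $\psi$ is a nontrivial character of $\BA/k$ and $\tr$ is the reduced trace. We say that $\pi$ has one of these periods if the form is nonzero on $\pi$.

When $D=k$, $\pi$ has a Shalika period exactly when $L(s,\pi,\wedge^2)$ has a pole at $s=1$ \cite{js}. It has a linear period exactly when, in addition, $L(\frac12,\pi)\ne0$ \cite{fj}. The first result rests on Whittaker functions, which do not exist for $D\neq k$. Jacquet and Martin \cite{jm} conjectured, for $m=1$, that a Shalika period on $\pi$ forces one on its Jacquet-Langlands transfer. The converse already fails for quaternion algebras \cite{gt}, and to our knowledge no substitute was known for general $D$. We determine both periods for all $D$, $m$ and $\pi$.

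The transfer $\pi'$ of $\pi$ to $\GL_{2md}(\BA)$ is a discrete automorphic representation. Thus $\pi'=\Speh(\sigma,r)$ for a unique integer $r\geq1$ and a unique unitary cuspidal representation $\sigma$ of $\GL_{2md/r}(\BA)$. It is cuspidal only when $r=1$. At a place $v$, let $d_v$ be the index of $D\otimes k_v$ and write
\begin{equation}\label{eq.sigma}
\sigma_v=\delta_1|\det|^{e_1}\times\cdots\times\delta_l|\det|^{e_l},\qquad -\tfrac12<e_i<\tfrac12,
\end{equation}
with $\delta_i$ a unitary square-integrable representation of $\GL_{n_i}(k_v)$. The numbers $rn_i/d_v$ are integers because $\pi'$ is a transfer. Call $\delta_i$ \emph{symplectic} if its Langlands parameter is, and put
$$b_v(\pi)=\#\{i:\ e_i=0,\ \delta_i\text{ is symplectic, and } rn_i/d_v\text{ is odd}\}.$$
A symplectic $\delta_i$ has even $n_i$, so $b_v(\pi)=0$ when $d_v$ is odd.

\begin{thm}\label{thm.shalika}
The representation $\pi$ has a Shalika period if and only if
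\begin{enumerate}
\item $L(s,\sigma,\wedge^2)$ has a pole at $s=1$, and
\item $b_v(\pi)=0$ for every place $v$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm.linear}
The representation $\pi$ has a linear period if and only if it has a Shalika period and $L(\frac12,\pi)\neq0$. Here $L(s,\pi)$ is the completed Godement-Jacquet $L$-function of $\pi$ itself.
\end{thm}

Theorem \ref{thm.shalika} and \cite{js} give the following. Its case $m=r=1$ contains the conjecture of Jacquet and Martin.

\begin{cor}
If $\pi$ has a Shalika period, then so does $\sigma$. The converse holds when $d$ is odd.
\end{cor}

\begin{remark}
Representations with $r>1$ are non-tempered, and they are plentiful. Let $\sigma$ be a cuspidal representation of $\GL_{2m}(\BA)$ satisfying condition 1, which is a principal series wherever $D$ ramifies. Then $\Speh(\sigma,d)$ is the transfer of a cuspidal $\pi$ \cite{ba,br}, and $\pi$ has a Shalika period. Suppose also that $d$ is even and that the trivial character is not among the inducing characters at the ramified places of $D$. Then $\pi$ has a linear period, even if $L(\frac12,\sigma)=0$. See Remark \ref{rem.value}.
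\end{remark}

\paragraph{Some related work}
Jacquet and Martin proved their conjecture for quaternion algebras under local hypotheses. Jiang, Nien and Qin \cite{jnq} treated general $D$, again under additional hypotheses. Gan and Takeda \cite{gt} obtained a complete criterion for $m=1$ and $D$ a quaternion algebra split at infinity, by the theta correspondence. Theorem \ref{thm.shalika} agrees with their answer for both $r=1$ and $r=2$. They also allow a twist by a character of the Shalika subgroup, which we do not consider.

Zhang \cite{zh} conjectured that linear periods pass from $\pi$ to $\pi'$ when $r=1$. He proved the non-archimedean smooth transfer for the relevant trace formula, and asked how linear and Shalika periods are related on inner forms. Matringe, Offen and Yang \cite{moy} proved his conjecture, together with a criterion for linear periods when $r=1$. What Theorem \ref{thm.linear} adds is the case $r>1$ and the relation with Shalika periods.

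Our global strategy is that of \cite{moy}, which builds on \cite{jlr}: a period on $\pi$ is detected by a pole of an intertwining period on $\pi\times\pi^\vee$. We let the linear period vary in a family $\CP_t$. The unfolding of \cite{fj} shows that a generic member of this family detects the Shalika period. The multiplicativity of intertwining periods, and the use of globalization for their functional equations, follow \cite{ma,sx,moy}. For square-integrable representations we rely on \cite{bw,almsy}.

The local analysis of \cite{moy} concerns representations with exponents in $(-\frac12,\frac12)$, which excludes $r>1$. Our main local result, Theorem \ref{thm.order}, covers all unitary representations. To prove it we realize $\pi_v\times\pi_v^\vee$ as a quotient of its own standard module and move the intertwining period there. A second difficulty is that $\pi_v$ and $\pi'_v$ may have different Langlands parameters when $r>1$. Proposition \ref{prop.compare} measures the effect of this, and produces the numbers $b_v(\pi)$.

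\paragraph{Structure of this article}
In \S\ref{sec.notation} we collect the known results that we use. In \S\ref{sec.global} we relate the periods to a pole of a global intertwining period. Its local factors are studied in \S\ref{sec.local}. In \S\ref{sec.main} we state Theorem \ref{thm.order} and deduce the main theorems from it. It is proved in \S\ref{sec.order}.

\section{Notations and conventions}\label{sec.notation}

\paragraph{Representations}
In local statements, $F$ is a local field of characteristic $0$ and $D$ is a central division $F$-algebra of index $d$. We write $\nu$ for the absolute value of the reduced norm, $\pi[s]=\pi\otimes\nu^s$, and $\times$ for normalized parabolic induction. Maximal compact subgroups are the standard ones and are denoted by $K$. Archimedean representations are Casselman-Wallach representations, and linear forms on them are continuous. A product of irreducible unitary representations is irreducible (see \cite{se,br} and the references there).

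An irreducible $\pi$ is the Langlands quotient of a product $\Delta_1\times\cdots\times\Delta_l$. Here $\Delta_i=\delta_i[e_i]$, the $\delta_i$ are unitary and square-integrable, and the real \emph{exponents} $e_i$ are non-increasing. The parameter $\phi_\pi$ is the sum of the parameters of the Jacquet-Langlands transfers of the $\Delta_i$. All $L$-factors of $\pi$ are those of $\phi_\pi$. The standard one is the factor of \cite{gj}.

We write $\ord$ for the order of the \emph{pole} at $s=0$, which is negative at a zero. For a meromorphic family of linear forms on induced representations, it is the largest order attained on a flat section. It can be tested on $K$-finite sections. A \emph{unit} is an entire function without zeros, and $\sim$ means equality up to a unit.

\paragraph{Intertwining operators}
Let $\ba,\bb$ be two orderings of a finite family of essentially square-integrable representations, each twisted by a complex variable. Let $I(\ba)$ be the product in the order $\ba$. We obtain $N(\bb|\ba):I(\ba)\to I(\bb)$ by dividing the standard intertwining operator by
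$$\prod L(0,\Delta\times\Delta'^\vee)/L(1,\Delta\times\Delta'^\vee).$$
The product is over the pairs such that $\Delta$ precedes $\Delta'$ in $\ba$ and follows it in $\bb$. Call an ordering \emph{dominant} if the exponents are non-increasing. We use the following facts (\cite{ar}, \cite[Ch.~2, \S2]{ac}).
\begin{itemize}
\item[(N1)] $N(\mathbf c|\bb)N(\bb|\ba)\sim N(\mathbf c|\ba)$. The transpose of a normalized operator is a normalized operator, up to a unit.
\item[(N2)] $N(\bb|\ba)$ is holomorphic at any point where every reversed pair is dominant in $\ba$. If $\ba$ is dominant and the reverse of $\bb$ is dominant, its image is the Langlands quotient of $I(\ba)$.
\end{itemize}
Hence, if $\ba$ is dominant, $N(\bb|\ba)$ is holomorphic and nonzero for every $\bb$. Indeed it is the first factor in a holomorphic factorization of the operator from $\ba$ to its reverse.

\paragraph{The Jacquet-Langlands correspondence}
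We use the global correspondence, multiplicity one and strong multiplicity one from \cite{ba,br}. Keep the notation \eqref{eq.sigma}. Then $\pi'_v$ is the product of the twisted Speh representations $u(\delta_i,r)[e_i]$, and $\pi_v$ is the irreducible product of their transfers. We recall the parameter of the transfer of $u(\delta,r)$ from \cite[\S3]{ba} and \cite[\S13]{br}. Put $X_j=\{\frac{j-1}2,\frac{j-3}2,\dots,\frac{1-j}2\}$.

Let $F$ be $p$-adic, and let $\delta$ have parameter $\rho\otimes S_a$. Here $\rho$ is an irreducible representation of $W_F$, and $S_a$ is the $a$-dimensional irreducible representation of $\mathrm{SL}_2$. For $l\geq0$, define the \emph{segment} $[l,c]=\rho\otimes S_l\otimes|\cdot|^c$. It has \emph{center} $c$ and \emph{top} $c+\frac{l-1}2$, and it is zero if $l=0$. The parameter of $u(\delta,r)$ is $\bigoplus_{c\in X_r}[a,c]$. Put
$$d_\rho=d/\gcd(d,\dim\rho),\qquad n_\rho=\dim\rho/\gcd(d,\dim\rho).$$
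When $d_\rho\mid l$, the segment $[l,c]$ is the parameter of an essentially square-integrable representation of $G_{n_\rho l/d_\rho}$.

The representation $u(\delta,r)$ transfers if and only if $d_\rho$ divides $a$ or $r$. If $d_\rho\mid a$, the parameter is unchanged. Otherwise write $a=a^-+b$ with $d_\rho\mid a^-$ and $0<b<d_\rho$, and put $a^+=a^-+d_\rho$. The transfer then has parameter
\begin{equation}\label{eq.transfer}
\bigoplus_{c\in X_b+d_\rho X_{r/d_\rho}}[a^+,c]\ \oplus\bigoplus_{c\in X_{d_\rho-b}+d_\rho X_{r/d_\rho}}[a^-,c].
\end{equation}
If we retain the segments of length $0$, both parameters have the multiset of tops $\frac{a-1}2+X_r$. They also have the same cuspidal support.

Let $D=\BH$. If $\delta$ is a representation of $\GL_2(\BR)$, the parameter is unchanged. If $\delta$ is a character $\chi$, then $r$ must be even and the transfer is $\chi\circ\mathrm{Nrd}$. Its parameter is obtained by replacing
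\begin{equation}\label{eq.real}
\chi|\cdot|^{c+\frac12}\oplus\chi|\cdot|^{c-\frac12}\quad\text{with}\quad\phi_1\otimes\chi|\cdot|^c,\qquad c\in2X_{r/2},
\end{equation}
where $\phi_1$ is the parameter of the trivial representation of $\BH^\times$.

In all cases the exponents of $\pi_v$ lie in $(-\frac r2,\frac r2)$. By the multiplicativity of $\gamma$-factors,
\begin{equation}\label{eq.gamma}
\gamma(s,\phi_{\pi_v}\otimes\phi_{\pi_v})\sim\gamma(s,\phi_{\pi'_v}\otimes\phi_{\pi'_v}).
\end{equation}

\paragraph{$L$-functions}
Let $\sigma$ be a unitary cuspidal representation of $\GL_N(\BA)$. The completed functions $L(s,\sigma,\wedge^2)$ and $L(s,\sigma,\Sym^2)$ are meromorphic and satisfy their functional equations up to a unit \cite{sh90,he}. Suppose that $\sigma$ is self-dual. Then one of them has simple poles at $0$ and $1$, and the other is finite and nonzero at these points \cite{sh81}. Both are finite and nonzero at all other integers, by absolute convergence and the functional equations. Put $\epsilon(\sigma)=1$ if $L(s,\sigma,\wedge^2)$ has the poles, and $\epsilon(\sigma)=-1$ otherwise.

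Given $t\in\BC$ we set, locally and globally,
$$Q_\pi(s)=\frac{L(2s,\pi,\wedge^2)}{L(1+2s,\pi,\Sym^2)},\qquad
\Lambda_\pi(s)=L(\tfrac12+s+t,\pi)\,L(\tfrac12+s-t,\pi)\,Q_\pi(s).$$
Define a character of $H_{2n}$ by $\chi_t(\diag(h_1,h_2))=\nu(h_1)^t\nu(h_2)^{-t}$. A linear form is \emph{$t$-invariant} if it transforms under $H_{2n}$ by $\chi_t^{-1}$. Finally, we let $G_{2n}$ act on $V=V^+\oplus V^-=D^n\oplus D^n$. A subspace of $V$ is \emph{graded} if it is the sum of its intersections with $V^+$ and $V^-$.

\section{Global periods}\label{sec.global}

Write $[H]=Z(\BA)H(k)\bs H(\BA)$.

\paragraph{Unfolding}
Let $\pi$ be as in the introduction, realized on smooth cusp forms. By rapid decay,
$$\CP_t(\varphi)=\int_{[H_{2m}]}\varphi(h)\chi_t(h)\,dh$$
is an entire function of $t$, and $\CP_0=\CP$.

\begin{prop}\label{prop.unfold}
If $\CS$ vanishes on $\pi$, then so does every $\CP_t$. Otherwise $\CP_t$ is nonzero on $\pi$ for all $t$ outside a discrete subset of $\BC$.
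\end{prop}

\begin{proof}
Put $n(x)=\sm1x01$ and expand $\varphi=\sum_\xi\varphi_\xi$. Here $\xi\in\Hom_D(V^+,V^-)$, and $\varphi_\xi$ is the Fourier coefficient for the character $n(x)\mapsto\psi(\tr\,\xi x)$. We first show that $\sum_\xi|\varphi_\xi\chi_t|$ is integrable over $[H_{2m}]$ when $\Re t$ is large.

Take $h=\diag(h_1,h_2)$ with $h_1,h_2$ in Siegel sets and $\nu(h_1)\nu(h_2)=1$. Let $a_1,\dots,a_m$ and $b_1,\dots,b_m$ be their positive real diagonal components, and put $\mu=\max(1,a_1,b_m^{-1})$. The element $n(x)$ fixes the first basis vector and the last coordinate function on $V$. So the height of $n(x)h$ modulo $Z(\BA)G_{2m}(k)$ is $\gg\mu^c$ for some $c>0$. Hence $\sup_x|\varphi(n(x)h)|\ll\mu^{-R}$ for every $R$, and likewise for the derivatives of $\varphi$. A Sobolev estimate in $x$ gives
$$\sum_\xi|\varphi_\xi(h)|\ll\|h\|^C\mu^{-R},$$
with $C$ independent of $R$. The Siegel inequalities bound every $a_i$ and every $b_j^{-1}$ by a multiple of $\mu$. With $\tau=\nu(h_1)/\nu(h_2)$, it follows that $\tau\ll\mu^{C'}$ and $\|h\|\ll(\mu\max(1,\tau^{-1}))^{C'}$. As $|\chi_t(h)|=\tau^{\Re t}$, the claim follows.

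We may therefore unfold according to the $H_{2m}(k)$-orbits of $\xi$. Suppose that $Y=\ker\xi\neq0$. The unipotent radical of the stabilizer of $Y$ in $G_{2m}$ is $\Hom(V^+/Y,Y)\times\Hom(V^-,Y)$. The first factor lies in the stabilizer of $\xi$ in $H_{2m}$. The character attached to $\xi$ is trivial on the second factor. So this orbit contributes $0$ by cuspidality. Only the orbit of $\xi=1$ remains, and for $\Re t$ large
\begin{equation}\label{eq.unfold}
\CP_t(\varphi)=\int_{G_m(\BA)}\CS\big(\pi(\diag(g,1))\varphi\big)\nu(g)^t\,dg.
\end{equation}
This proves the first assertion.

Suppose that $\CS(\varphi)\ne0$, and fix a large $t$. The integrand of \eqref{eq.unfold} defines a nonzero finite complex measure on $\Mat_m(D_\BA)$. Let $\Phi$ be a Schwartz function on this space. Replacing $\varphi$ by $\int\Phi(x)\pi(n(x))\varphi\,dx$ multiplies the integrand by the Fourier transform $\widehat\Phi(g)$. For some $\Phi$ the integral is then nonzero. Since $\CP_t$ is entire in $t$, we are done.
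\end{proof}

\paragraph{The global intertwining period}
Now let $n\geq1$ be arbitrary and $t\in i\BR$. Let $\pi$ be a cuspidal representation of $G_n(\BA)$ whose central character is trivial on $\BR_{>0}$, and realize $\pi^\vee$ as $\bar\pi$. Let $P\subset G_{2n}$ be the stabilizer of $V^+$, with unipotent radical $U$. Put
$$\Ht(u\,\diag(g_1,g_2)\kappa)=\log\big(\nu(g_1)/\nu(g_2)\big),\qquad u\in U(\BA),\ \kappa\in K.$$
For $K$-finite $f\in\pi\times\pi^\vee$ we have the section $f_s=fe^{s\Ht}$ of $\pi[s]\times\pi^\vee[-s]$, the Eisenstein series $E(f,s)$, and the intertwining operator $M(s)$. Put $\eta=\sm1011$ and
\begin{equation}\label{eq.globalJ}
J_\pi(f,s)=\int_{G_n(\BA)}\pair{f_s(\eta\,\diag(x,1))}\,\nu(x)^t\,dx,
\end{equation}
where $\pair{\ }$ is the Petersson pairing on $\pi\otimes\pi^\vee$.

\begin{prop}\label{prop.ms}
\begin{enumerate}
\item The integral \eqref{eq.globalJ} converges absolutely for $\Re s$ large and continues meromorphically. It satisfies $J_{\pi^\vee}(M(s)f,-s)=J_\pi(f,s)$.
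\item Suppose that $n$ is even and that $\pi$ is self-dual with trivial central character. Then $\ord J_\pi\leq1$, with equality if and only if $\CP_t$ is nonzero on $\pi$.
\end{enumerate}
\end{prop}

\begin{proof}
For large $T$, Arthur's truncation $\Lambda^TE(f,s)$ is a meromorphic family of rapidly decreasing functions, holomorphic at $s=0$ \cite{mw}. For $\Re s$ large,
$$\Lambda^TE(f,s)(g)=\sum_{\gamma\in P(k)\bs G_{2n}(k)}
\Big(f_s\one_{\Ht\leq T}-(M(s)f)_{-s}\one_{\Ht>T}\Big)(\gamma g).$$
Each summand is $O(\|\gamma g\|_P^{-R})$, where $\|\cdot\|_P$ is the height modulo $Z(\BA)P(k)U(\BA)$ and $R\to\infty$ as $\Re s\to\infty$. By the standard estimates for pseudo-Eisenstein series \cite[\S2]{bpcz}, the sum of the absolute values is integrable over $[H_{2n}]$ for $\Re s$ large. We integrate against $\chi_t$ and unfold.

The cosets $\gamma$ correspond to the $n$-dimensional subspaces $W=\gamma^{-1}V^+$. Their $H_{2n}(k)$-orbits are classified by the dimensions of $W^\pm=W\cap V^\pm$. Put $Y=W^+\oplus W^-$.

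Suppose that $Y=0$. We may take $\gamma=\eta$, and the stabilizer is the diagonal $G_n$. The function $\Ht(\eta h)$ is bounded above on $H_{2n}(\BA)$, by \eqref{eq.cartan} below. For large $T$, this orbit contributes $J_\pi(f,s)$.

Suppose that $0\neq Y\neq W$. Consider the elements $1+u$, with $u:V/Y\to Y$ preserving the grading. They form a unipotent subgroup of the stabilizer of $W$ in $H_{2n}$, which acts trivially on $V/W$. The space $W/Y$ injects into both $V^+/W^+$ and $V^-/W^-$. So the image of this subgroup in $\GL(W)$ is the whole unipotent radical $\Hom(W/Y,Y)$. This orbit contributes $0$ by cuspidality.

Suppose that $Y=W$, and put $a=\dim W^+$ and $b=n-a$. The stabilizer is a parabolic subgroup of $H_{2n}$. Use the Iwasawa decomposition, and integrate first over the element acting by $z\in\BR_{>0}$ on $W$ and trivially on a graded complement. On this element the three relevant characters are
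$$\delta_P^{1/2}=|z|^{d^2n^2/2},\qquad\delta_{P\cap H}=|z|^{2d^2ab},\qquad\chi_t=|z|^{d(a-b)t},$$
and $\Ht=nd\log|z|$. Put $c_a=\frac1n\big(\frac d2(a-b)^2+(a-b)t\big)$. We obtain
\begin{multline}\label{eq.ms}
\int_{[H_{2n}]}\Lambda^TE(f,s)\,\chi_t=J_\pi(f,s)\\
+\sum_{a=0}^n\left(\frac{e^{(c_a+s)T}}{c_a+s}I_a(f)+\frac{e^{(c_a-s)T}}{c_a-s}I_a(M(s)f)\right).
\end{multline}
The linear forms $I_a$ do not depend on $s$. They are averages, over $K\cap H_{2n}(\BA)$, of convergent periods of cusp forms. This gives the continuation of $J_\pi$. The left side of \eqref{eq.ms} and the sum over $a$ are both unchanged by $(f,s)\mapsto(M(s)f,-s)$. This proves part 1.

In part 2, $\Re c_a>0$ unless $a=n/2$, and $c_{n/2}=0$. Up to a positive constant,
$$I_{n/2}(f)=\int_{K\cap H_{2n}(\BA)}(\CP_t\otimes\CP_t)(f(w\kappa))\,d\kappa$$
for a permutation matrix $w$. The orbit is closed, so $I_{n/2}\neq0$ exactly when $\CP_t\neq0$. By Lemma \ref{lem.sign} below, $M(0)=-1$. So \eqref{eq.ms} shows that the pole of $J_\pi(f,s)$ at $0$ is at most simple, with residue $-2I_{n/2}(f)$.
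\end{proof}

The next lemma is classical when $D=k$. We give an argument that needs no genericity. For the local theory of such signs on inner forms, see \cite{akms}.

\begin{lem}\label{lem.sign}
Let $\pi$ be a cuspidal representation of $G_n(\BA)$ with trivial central character. Let $\mathcal M(z)$ be the intertwining operator on $\pi[\frac z2]\times\pi[-\frac z2]$. Then $\mathcal M(0)=-1$.
\end{lem}

\begin{proof}
Since $\pi\times\pi$ is irreducible and $\mathcal M(0)^2=1$, the operator $\mathcal M(0)$ is a scalar $c=\pm1$. Let $\pi'=\Speh(\sigma,r)$ be the transfer of $\pi$. The partial quotient $L^S(z,\pi'\times\pi'^\vee)/L^S(z+1,\pi'\times\pi'^\vee)$ has a simple pole at $z=r$.

The exponents of $\pi_v$ lie in $(-\frac r2,\frac r2)$. So the local standard operators which move $\pi_v[z]$ past $\pi_v$, or past $\pi_v\times\pi_v$, are holomorphic at $z=r$. They are nonzero there, as one sees on sections supported in the big cell. Thus $\mathcal M$ has a simple pole at $r$. If $R$ is its residue, the composite
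$$R_{23}R_{12}:\pi[r]\times\pi\times\pi\longrightarrow\pi\times\pi\times\pi[r]$$
is nonzero.

Consider the Eisenstein series $E(f,\lambda)$ on $G_{3n}$ induced from $\pi[\lambda_1]\otimes\pi[\lambda_2]\otimes\pi[\lambda_3]$. Its constant term shows that
$$(\lambda_1-\lambda_2-r)(\lambda_1-\lambda_3-r)E(f,\lambda)$$
is holomorphic at $\lambda=(\frac{2r}3,-\frac r3,-\frac r3)$ \cite[I.4.10]{mw}. Only the two Weyl elements that move the first block to the end survive at this point. The value there is an automorphic form with cuspidal constant term $(1+c)R_{23}R_{12}f$ and exponent $(-\frac r3,-\frac r3,\frac{2r}3)$. It is square-integrable by Langlands' criterion \cite[I.4.11]{mw}.

If $c=1$, this form is nonzero for some $f$. At almost all places, the Satake parameter of $\pi_v[\frac{2r}3]\times\pi_v[-\frac r3]\times\pi_v[-\frac r3]$ is then Hermitian. But if $e$ is the largest exponent of $\pi_v$, the extreme exponents of this product are $e+\frac{2r}3$ and $-e-\frac r3$. This is a contradiction.
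\end{proof}

\section{Local intertwining periods}\label{sec.local}

Let $F$ be local and $t\in i\BR$. Let $\pi$ be a representation of $G_n$ of finite length, and $f_s$ a flat section of $\pi[s]\times\pi^\vee[-s]$. We define
$$J_\pi(f,s)=\int_{G_n}\pair{f_s(\eta\,\diag(x,1))}\,\nu(x)^t\,dx,$$
where $\pair{\ }$ is the canonical pairing. This is an integral over the open $H_{2n}$-orbit in $P\bs G_{2n}$, and $J_\pi(s)$ is $t$-invariant. On sections supported in that orbit it is entire, and it is not identically zero at any $s$.

\paragraph{Convergence}
Write $x=\kappa_1a\kappa_2$ in the Cartan decomposition, with $a=\diag(a_1,\dots,a_n)$. The $a_i$ are positive reals, or powers of a uniformizer of $D$ whose $d$-th power lies in $F$. If $\nu(a_i)\leq1$, put $\varepsilon_i=1$ and $a_i^\flat=a_i$. Otherwise put $\varepsilon_i=-1$ and $a_i^\flat=-a_i^{-1}$. In each coordinate, use one of the identities
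$$\sm{a_i}0{a_i}1=\sm{a_i}001\sm10{a_i}1,\qquad\sm{a_i}0{a_i}1=\sm{-1}{a_i}0{a_i}\sm011{a_i^{-1}},$$
according as $\varepsilon_i=1$ or $-1$. Let $\gamma(a)\in G_{2n}$ be assembled from the second factors. Then
\begin{equation}\label{eq.cartan}
\pair{f_s(\eta\,\diag(x,1))}=\nu(a^\flat)^{s+\frac{nd}2}
\pair{(\pi(a^\flat)\otimes1)\,f_s\big(\gamma(a)\diag(\kappa_2,\kappa_1^{-1})\big)}.
\end{equation}
The matrices $\gamma(a)$ stay in a compact set. For fixed signs $\varepsilon$, they tend to a permutation matrix $\gamma_\varepsilon$ as all $a_i^\flat\to0$. Put $x_i=-\log\nu(a_i^\flat)\geq0$. The Haar density of $a$ is
$$O\Big(\exp\big(d\sum_{i<j}|\varepsilon_ix_i-\varepsilon_jx_j|\big)\Big).$$
Matrix coefficients have moderate growth, so $J_\pi(f,s)$ converges absolutely for $\Re s$ large.

\paragraph{Multiplicativity}
A morphism $T:\pi_1\to\pi_2$ clearly gives
\begin{equation}\label{eq.funct}
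J_{\pi_2}(s)\circ(T\times1)=J_{\pi_1}(s)\circ(1\times{}^tT)\quad\text{on }\pi_1[s]\times\pi_2^\vee[-s].
\end{equation}
Let $\ell_1,\ell_2$ be $t$-invariant forms on representations $\Pi_1,\Pi_2$ of $G_{2n_1},G_{2n_2}$. Let $w$ exchange the middle two blocks of the partition $(n_1,n_2,n_1,n_2)$, and put
$$C(\ell_1\otimes\ell_2)(f)=\int_{K\cap H_{2n_1+2n_2}}(\ell_1\otimes\ell_2)(f(w\kappa))\,d\kappa,\qquad f\in\Pi_1\times\Pi_2.$$
This is an integral over the closed orbit of graded subspaces of dimension $(n_1,n_1)$. On the stabilizer, its modulus character equals the square root of that of the inducing parabolic subgroup. Hence $C(\ell_1\otimes\ell_2)$ is $t$-invariant. It is nonzero if $\ell_1$ and $\ell_2$ are. We define $C$ for more factors in the same way.

\begin{lem}\label{lem.mult}
If $\pi=\pi_1\times\pi_2$, then for $\Re s$ large
$$J_\pi(s)=C\big(J_{\pi_1}(s)\otimes J_{\pi_2}(s)\big)\circ M_{23}(s),$$
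where $M_{23}(s)$ is the standard operator exchanging $\pi_2[s]$ and $\pi_1^\vee[-s]$.
\end{lem}

\begin{proof}
Let $B\subset G_n$ be the parabolic subgroup with Levi factor $L=G_{n_1}\times G_{n_2}$. The pairing on $\pi\otimes\pi^\vee$ is an integral over $B\bs G_n$. So $J_\pi(f,s)$ is an absolutely convergent integral over $\Delta B\bs H_{2n}$, where $\Delta$ is the diagonal embedding. Use block matrix units $e_{ij}$ for the partition $(n_1,n_2,n_1,n_2)$. We integrate successively over the group $\{1+ye_{34}\}$, over $\Delta L\bs(L\times L)$, and over $(B\times B)\bs H_{2n}$. Since $\eta=1+e_{31}+e_{42}$,
$$\eta(1+ye_{34})=(1+ye_{34})(1-ye_{32})\eta.$$
So the first integration gives $(M_{23}f_s)(w\eta\,\cdot)$. As $w\eta w^{-1}=\diag(\eta,\eta)$, the second applies $J_{\pi_1}\otimes J_{\pi_2}$. The third applies $C$.
\end{proof}

\begin{cor}\label{cor.cont}
Let $\pi$ be a product of irreducible representations. Then $J_\pi(s)$ continues meromorphically. If $F$ is $p$-adic, it is rational in $p^{-s}$. If $F$ is archimedean, its poles lie on finitely many horizontal lines. If $D=F$, $\pi$ is irreducible and unramified, and $f$ is the normalized spherical section, then $J_\pi(f,s)=\Lambda_\pi(s)$ for the standard measures.
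\end{cor}

\begin{proof}
By \eqref{eq.funct}, Lemma \ref{lem.mult} and the subrepresentation theorem, it suffices to treat two cases. If $\pi$ is supercuspidal, then \eqref{eq.cartan} vanishes unless the $x_i-x_j$ are bounded, and the integral is a finite sum of geometric series. If $F$ is archimedean and $n=1$, expand $f_s(\gamma(a)\,\cdot)$ in a Taylor series at $a^\flat=0$.

For an unramified character with Satake parameter $\alpha$, put $y=\alpha q^{-s-1/2}$, where $q$ is the residue cardinality. Then \eqref{eq.cartan} gives
$$J_\pi(f,s)=\frac1{1-yq^{-t}}+\frac{yq^t}{1-yq^t}=\frac{1-y^2}{(1-yq^{-t})(1-yq^t)}=\Lambda_\pi(s).$$
The general case follows from Lemma \ref{lem.mult} and the Gindikin-Karpelevich formula.
\end{proof}

Put $J^\natural_\pi=J_\pi/\Lambda_\pi$. Let $\Sigma=\Delta_1\times\cdots\times\Delta_l$ be a product of essentially square-integrable representations, and define $\Lambda_\Sigma$ by the sum of their parameters. Then
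$$\Lambda_\Sigma(s)=\prod_i\Lambda_{\Delta_i}(s)\prod_{i<j}\frac{L(2s,\Delta_i\times\Delta_j)}{L(1+2s,\Delta_i\times\Delta_j)}.$$
So Lemma \ref{lem.mult} gives
\begin{equation}\label{eq.mult}
J^\natural_\Sigma(s)\sim C\Big(\bigotimes_iJ^\natural_{\Delta_i}(s)\Big)\circ N,
\end{equation}
where $N$ is the normalized operator from $\Sigma[s]\times\Sigma^\vee[-s]$ to $\prod_i(\Delta_i[s]\times\Delta_i^\vee[-s])$.

\paragraph{Square-integrable representations}
Let $\delta$ be a unitary square-integrable representation of $G_n$. We use two known results for $n$ even.
\begin{itemize}
\item[(D1)] If $\delta$ has a nonzero $t$-invariant form for some $t\in i\BR$, then $\delta$ is symplectic. If $\delta$ is symplectic, it has a nonzero $H_n$-invariant form.
\item[(D2)] The space of $H_{2n}$-invariant forms on the irreducible unitary representation $\delta\times\delta^\vee$ has dimension at most one.
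\end{itemize}
For $p$-adic $F$, the existence of a $t$-invariant form on $\delta$ is equivalent to that of a Shalika functional \cite[\S3.1]{almsy}. The latter is equivalent to $\delta$ being symplectic \cite[Theorems 6.1 and 6.2]{bw}. For archimedean $F$, only $\GL_2(\BR)$ occurs. There symplectic means trivial central character, and (D1) is classical. Statement (D2) is \cite[Corollary 4.4]{zh} for $p$-adic $F$, and is proved in \cite{ag} for $\GL_4(\BR)$.

Put $a(\delta)=1$ if $\delta$ is symplectic and $n$ is odd, and $a(\delta)=0$ otherwise.

\begin{prop}\label{prop.ds}
The families $J_\delta(s)$ and $J_\delta^\natural(s)$ are holomorphic for $\Re s>0$. For all sufficiently small $t\in i\BR$, we have $\ord J^\natural_\delta=-a(\delta)$. If $n$ is odd, this holds for all $t\in i\BR$.
\end{prop}

\begin{proof}
Take $f$ to be $K$-finite. Let $x_{\min}$ and $x_{\max}$ be the extreme values of the $x_i$. For some $\alpha>0$, the matrix coefficients of $\delta$ at $a^\flat$ are
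$$O\Big(\exp\big(-\tfrac d2\sum_{i<j}|x_i-x_j|-\alpha(x_{\max}-x_{\min})\big)\Big).$$
Since $|\varepsilon_ix_i-\varepsilon_jx_j|=\max(x_i,x_j)-\varepsilon_i\varepsilon_j\min(x_i,x_j)$, we have
\begin{align*}
\sum_{i<j}\Big(|\varepsilon_ix_i-\varepsilon_jx_j|-\tfrac12|x_i-x_j|\Big)-\frac n2\sum_ix_i
&=-\frac12\sum_{i,j}\varepsilon_i\varepsilon_j\min(x_i,x_j)\\
&=-\frac12\int_0^\infty\Big(\sum_{i:\,x_i>u}\varepsilon_i\Big)^2du.
\end{align*}
So the product of \eqref{eq.cartan} and the Haar density is bounded by a multiple of
$$\exp\Big(-\Re s\sum_ix_i-\frac d2\Big(\sum_i\varepsilon_i\Big)^2x_{\min}-\alpha(x_{\max}-x_{\min})\Big).$$
This proves convergence for $\Re s>0$. It also shows that the regions with $\sum\varepsilon_i\neq0$ contribute functions holomorphic at $0$. In particular there is no pole if $n$ is odd.

Consider the region with $\sum\varepsilon_i=0$. Replace $\gamma(a)$ by $\gamma_\varepsilon$. Replace also the factors of the Haar density with $\varepsilon_i\neq\varepsilon_j$ by their leading exponentials. The error gains a factor $O(e^{-\alpha'x_{\min}})$ with $\alpha'>0$, so its integral is holomorphic at $0$. Let $z\in F^\times$ be a uniformizer, or a positive real number less than $1$. The substitution $a^\flat\mapsto za^\flat$ multiplies the main term by $\omega_\delta(z)|z|^{nds}$, where $\omega_\delta$ is the central character. Summing or integrating in this direction, we find that the pole at $0$ is at most simple. The remaining integral converges absolutely. So the residue $R_t(f)$ is continuous in $t$, and it depends only on the restriction of $f$ to the closed orbit $P\gamma_\varepsilon H_{2n}$.

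If $R_t\ne0$, Frobenius reciprocity on this orbit gives a nonzero $t$-invariant form on $\delta$. Then $\delta$ is symplectic by (D1).

Conversely, let $n$ be even and $\delta$ symplectic. Take $t=0$ and an invariant form $\ell\neq0$ on $\delta\simeq\delta^\vee$. The form $C(\ell\otimes\ell)$ is nonzero, and it vanishes on sections supported in the open orbit. If $J_\delta$ were holomorphic at $0$, then $J_\delta(0)$ would be an invariant form that does not vanish on all these sections. This contradicts (D2). So $R_0\ne0$, and $R_t\neq0$ for small $t$.

Thus $\ord J_\delta=1$ if $n$ is even and $\delta$ is symplectic, and $\ord J_\delta=0$ otherwise. Finally, $\Lambda_\delta$ is holomorphic and nonzero for $\Re s>0$. Its order at $0$ is $1$ if $\delta$ is symplectic, and $0$ otherwise.
\end{proof}

\begin{prop}\label{prop.fe}
Let $N(s):\delta[s]\times\delta^\vee[-s]\to\delta^\vee[-s]\times\delta[s]$ be the normalized operator. Then $J^\natural_{\delta^\vee}(-s)\circ N(s)\sim J^\natural_\delta(s)$.
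\end{prop}

\begin{proof}
Choose a number field with a place $v$ whose completion is $F$, such that $v$ is the only place above the underlying place of $\BQ$. Choose a cuspidal representation of $\GL_{nd}$ over this field whose component at $v$ is a unitary unramified twist of the transfer of $\delta$. If $nd>1$, require also a supercuspidal component at another finite place $v'$. Such representations exist (\cite[Ch.~1, Lemma 6.5]{ac}, \cite{shin}). In the archimedean case they come from Hecke characters or holomorphic newforms.

Transfer this representation to the inner form which is $G_n$ at $v$ and is split outside $\{v,v'\}$. We obtain a cuspidal $\pi$, which we twist so that its central character is trivial on $\BR_{>0}$. Twisting $\delta$ only translates $s$, so we may assume that $\pi_v=\delta$. At every place, $\pi$ and its generic transfer have the same parameter.

Let $S$ be a large finite set of places. Put $r_\pi(s)=L(2s,\pi\times\pi)/L(1+2s,\pi\times\pi)$ and $N_w=M_w/r_{\pi_w}$. The functional equations of the completed $L$-functions give $r_\pi(s)\Lambda_{\pi^\vee}(-s)\sim\Lambda_\pi(s)$. By Proposition \ref{prop.ms} and Corollary \ref{cor.cont},
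$$\bigotimes_{w\in S}J^\natural_{\pi_w^\vee}(-s)\circ N_w(s)\sim\bigotimes_{w\in S}J^\natural_{\pi_w}(s).$$
Hence there are meromorphic functions $u_w$ such that
$$J^\natural_{\pi_w^\vee}(-s)\circ N_w(s)=u_w(s)J^\natural_{\pi_w}(s),\qquad\prod_{w\in S}u_w\sim1.$$
For a prime $p$, the function $U_p=\prod_{w\mid p}u_w$ is rational in $p^{-s}$. For archimedean $w$, evaluate on sections supported in the open orbit. By Corollary \ref{cor.cont}, the poles of $u_w$ then lie on finitely many horizontal lines.

Suppose that $U_p$ has a zero $s_0$. Every point of $s_0+\frac{2\pi i}{\log p}\BZ$ must then be a pole of another factor. The archimedean factors have finitely many poles in this set. So does each $U_{p'}$ with $p'\neq p$, because $\log p/\log p'$ is irrational. This is a contradiction, so no $U_p$ has a zero.

Thus $u_v$ has no zero if $v$ is finite, and no pole if $v$ is archimedean. The same is true of the function $u_v^\vee$ attached to $\delta^\vee$. By (N1), $u_v(s)u_v^\vee(-s)\sim1$. So $u_v$ is a unit.
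\end{proof}

\section{Proof of the main theorems}\label{sec.main}

Let $\pi$ be the Langlands quotient of $\delta_1[e_1]\times\cdots\times\delta_l[e_l]$. Put $a(\pi)=\sum_{e_i=0}a(\delta_i)$. This is $0$ when $D=F$. The following theorem is proved in \S\ref{sec.order}.

\begin{thm}\label{thm.order}
Let $\pi$ be an irreducible unitary representation of $G_n(F)$. For all sufficiently small $t\in i\BR$,
$$\ord J_\pi=\ord\Lambda_\pi-a(\pi).$$
If every $\delta_i$ is a representation of $G_1$, this holds for all $t\in i\BR$.
\end{thm}

\paragraph{Comparison of parameters}
We return to the notation of the introduction, and assume that $\pi$ is self-dual. Then so are $\pi'$ and $\sigma$. For a local or global parameter $\phi$, define
$$\beta(\phi)=\ord\frac{L(s,\wedge^2\phi)\,L(1+s,\wedge^2\phi)}{L(s,\Sym^2\phi)\,L(1+s,\Sym^2\phi)}.$$
The cross terms cancel, so $\beta$ is additive in $\phi$. We have the identity
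\begin{equation}\label{eq.beta}
2\ord Q_\phi=\ord\frac{L(s,\phi\otimes\phi)}{L(1+s,\phi\otimes\phi)}+\beta(\phi).
\end{equation}

\begin{lem}\label{lem.global}
We have $\ord Q_{\pi'}=\epsilon(\sigma)$.
\end{lem}

\begin{proof}
Apply \eqref{eq.beta} to $\bigoplus_{c\in X_r}\sigma[c]$. The first quotient telescopes to
$$\prod_{j=0}^{r-1}\frac{L(s-j,\sigma\times\sigma)}{L(s+1+j,\sigma\times\sigma)},$$
which has order $0$. The numbers $2c$ and $2c+1$, for $c\in X_r$, run once through the integers from $1-r$ to $r$. The quotient $L(s,\sigma,\wedge^2)/L(s,\sigma,\Sym^2)$ has pole order $\epsilon(\sigma)$ at $0$ and $1$, and order $0$ at the other integers. So $\beta=2\epsilon(\sigma)$.
\end{proof}

\begin{prop}\label{prop.compare}
For every place $v$,
$$\ord Q_{\pi_v}-a(\pi_v)=\ord Q_{\pi'_v}-b_v(\pi).$$
\end{prop}

\begin{proof}
For a self-dual local parameter $\phi$, the first term on the right of \eqref{eq.beta} is $-\ord\gamma(s,\phi\otimes\phi)$. By \eqref{eq.gamma} it is the same for $\pi_v$ and $\pi'_v$. We must therefore prove that
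$$\tfrac12\big(\beta(\phi_{\pi_v})-\beta(\phi_{\pi'_v})\big)-a(\pi_v)=-b_v(\pi).$$
Both sides are sums over the factors $u(\delta,r)[e]$ of $\pi'_v$. Fix one factor, and let $w$ be its contribution to the left side. Put $\Omega=r\dim\phi_\delta/d_v$. We must show that $w=-1$ if $e=0$, $\delta$ is symplectic and $\Omega$ is odd, and that $w=0$ otherwise.

If the transfer of this factor has unchanged parameter, the $\beta$-terms cancel. A summand of exponent $0$ occurs only if $e=0$ and $r$ is odd. It is then the transfer of $\delta$, a representation of $G_{\Omega/r}$. The assertion follows.

\emph{The $p$-adic case.} Suppose that \eqref{eq.transfer} applies. If $\rho$ is not self-dual, all $\beta$-terms vanish and no segment is symplectic, so $w=0$. Assume that $\rho$ is self-dual. Its sign $\varepsilon_\rho$ is $1$ if it is orthogonal and $-1$ if it is symplectic. Let $[l,c]$ be a segment with top $y$.

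For $0\leq j\leq l-1$, the summand $S_{2(l-j)-1}$ of $S_l\otimes S_l$ contributes a simple pole at $s=j-2y$ to $L(s,[l,c]\otimes[l,c])$, and no other real pole. This pole belongs to the symmetric square if $\varepsilon_\rho(-1)^j=1$, and to the exterior square otherwise. So $\beta([l,c])=0$ if $2y\notin\BZ$. This settles the case $e\ne0$. If $2y\in\BZ$, then
\begin{align*}
\beta([l,c])&=-\varepsilon_\rho(-1)^{2y}\big(\one_{0\leq2y\leq l-1}-\one_{-1\leq2y\leq l-2}\big)\\
&=\theta\,\big(\one_{c=0}-\one_{y=-1/2}\big),\qquad\text{where }\theta=-\varepsilon_\rho(-1)^{2y}.
\end{align*}
This remains true for $l=0$.

Let $e=0$, and let $\varepsilon=\varepsilon_\rho(-1)^{a-1}$ be the sign of $\delta$. All tops satisfy $2y\equiv a+r\pmod2$, so $\theta=(-1)^r\varepsilon$ for all our segments. A nonzero segment of center $0$ among them is symplectic exactly when $\theta=1$. The two multisets of tops agree. Hence
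$$w=\tfrac\theta2(z-z')-a_0.$$
Here $z$ counts the segments of center $0$ in \eqref{eq.transfer}, including those of length $0$. The number $z'$ is $1$ for odd $r$ and $0$ for even $r$, and $a_0$ is the contribution to $a(\pi_v)$. Recall that $\Omega=n_\rho ar/d_\rho$.

If $r/d_\rho$ is even, then $z=z'=a_0=0$ and $\Omega$ is even, as required. If $r/d_\rho$ is odd, then $[a^+,0]$ occurs exactly when $b$ is odd, and $[a^-,0]$ occurs exactly when $d_\rho-b$ is odd. There are two cases.
\begin{itemize}
\item Let $d_\rho$ be odd. Then $r$ is odd, $z=z'=1$ and $\theta=-\varepsilon$. The segment of center $0$ has length $l\equiv a\pmod 2$, so $n_\rho l/d_\rho\equiv\Omega\pmod2$. Thus $w=-a_0$, and $a_0=1$ exactly when $\varepsilon=-1$ and $\Omega$ is odd.
\item Let $d_\rho$ be even. Then $z'=0$ and $\theta=\varepsilon$. Also $n_\rho$ is odd, being prime to $d_\rho$, so $\Omega\equiv a\equiv b\pmod2$. If $a$ is even, then $z=0$ and $w=0$. If $a$ is odd, then $z=2$, and exactly one of the integers $n_\rho a^\pm/d_\rho$ is odd. So $w=1-1=0$ if $\varepsilon=1$, and $w=-1-0=-1$ if $\varepsilon=-1$.
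\end{itemize}

\emph{The real case.} Suppose that \eqref{eq.real} applies. Then $\delta=\chi$ is not symplectic, and we must show that $w=0$. Absorb the unramified part of $\chi$, and $e$, into $c$. We have $\wedge^2\phi_1=1$ and $L(s,\Sym^2\phi_1)=\Gamma_\BC(s+1)\Gamma_\BR(s+1)$. With $u=s+2c$, the duplication formula gives
$$\beta(\phi_1|\cdot|^c)=\ord\frac{\Gamma(u)}{\Gamma(u+1)^2\,\Gamma(u+2)}.$$
For the two characters that this summand replaces, $\beta=-\ord\big(\Gamma(u+1)\Gamma(u-1)\big)$. The difference is
$$\ord\frac1{(u-1)u^2(u+1)}=2\cdot\one_{c=0},$$
because $\Re c\in\BZ+e$ excludes $2c=\pm1$. The summand $\phi_1|\cdot|^c$ contributes $\one_{c=0}$ to $a(\pi_v)$. So $w=0$.
\end{proof}

\paragraph{Proof of Theorems \ref{thm.shalika} and \ref{thm.linear}}
Suppose that $\pi$ has either period. By Proposition \ref{prop.unfold}, it has a Shalika period. Then $\pi_v$ is self-dual at almost every place \cite{jr}, so $\pi$ is self-dual. Condition 1 of Theorem \ref{thm.shalika} also implies that $\pi$ is self-dual. We may therefore assume this.

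Take $t\in i\BR$ so small that Theorem \ref{thm.order} holds for every $\pi_v$. This is a condition at finitely many places. For a pure tensor $f$ and a large finite set $S$, Corollary \ref{cor.cont} gives
$$J_\pi(f,s)=c\,\Lambda_\pi^S(s)\prod_{v\in S}J_{\pi_v}(f_v,s),\qquad c\neq0.$$
Hence $\ord J_\pi=\ord\Lambda_\pi-\sum_va(\pi_v)$. By Lemma \ref{lem.global} and Proposition \ref{prop.compare},
\begin{equation}\label{eq.final}
\ord J_\pi=\ord\big(L(\tfrac12+s+t,\pi)L(\tfrac12+s-t,\pi)\big)+\epsilon(\sigma)-\sum_vb_v(\pi).
\end{equation}
The function $L(s,\pi)$ is entire \cite{gj}, so the first term is at most $0$. By Proposition \ref{prop.ms}, $\CP_t$ is nonzero on $\pi$ if and only if \eqref{eq.final} equals $1$. This happens exactly when
$$\epsilon(\sigma)=1,\qquad b_v(\pi)=0\text{ for all }v,\qquad L(\tfrac12+t,\pi)L(\tfrac12-t,\pi)\neq0.$$
For small $t\neq0$ the last condition holds automatically. Moreover, $\CP_t\neq0$ is then equivalent to $\CS\neq0$, by Proposition \ref{prop.unfold}. This proves Theorem \ref{thm.shalika}. Taking $t=0$ proves Theorem \ref{thm.linear}. \qed

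\begin{remark}\label{rem.value}
Assume that $\epsilon(\sigma)=1$. Then $L(\frac12,\pi')=\prod_{c\in X_r}L(\frac12+c,\sigma)$ vanishes if and only if $r$ is odd and $L(\frac12,\sigma)=0$.

The standard $L$-factor of a nonzero segment with top $y$ is $L(s+y,\rho)$. So, at a finite place, $L(s,\pi_v)/L(s,\pi'_v)$ is the product of the factors $L(s+y,\rho)^{-1}$ over the segments of length $0$. At a real place, \eqref{eq.real} contributes a multiple of $s+c-\frac12$ when $\chi(-1)=1$, and a nonzero constant otherwise. Here $c$ is normalized as in the last proof.

Thus $L(\frac12,\pi)$ has only one further source of vanishing. It occurs when some $\delta_i$ in \eqref{eq.sigma}, with $e_i=0$, is the untwisted Steinberg representation of $\GL_a(k_v)$, where $a<d_v$ and both $r/d_v$ and $d_v-a$ are odd. For $a=1$ the Steinberg representation means the trivial character.
\end{remark}

\section{The order of the pole}\label{sec.order}

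\subsection{Preparations}

Let $\pi$ be the Langlands quotient of $\Sigma=\Delta_1\times\cdots\times\Delta_l$, where $\Delta_i=\delta_i[e_i]$. For $\lambda\in\BC^l$, consider the $2l$ representations
$$\Delta_i[\lambda_i],\quad\Delta_i^\vee[-\lambda_i]\qquad(1\leq i\leq l).$$
Call an ordering $\bp$ of them \emph{paired} if the two members with index $i$ are adjacent for every $i$. On such a pair we use the form $J^\natural_{\Delta_i}(\lambda_i)$ or $J^\natural_{\Delta_i^\vee}(-\lambda_i)$, according to its order. Applying $C$ to the tensor product of these forms gives a form $B_\bp(\lambda)$ on $I(\bp)$. For an arbitrary ordering $\ba$, put
$$\CJ_\ba(\lambda)=B_\bp(\lambda)\circ N(\bp|\ba).$$

\begin{lem}\label{lem.weyl}
Up to a unit, $\CJ_\ba(\lambda)$ does not depend on the paired ordering $\bp$.
\end{lem}

\begin{proof}
By (N1), it suffices to compare two paired orderings for one convenient $\ba$. The exchange of the two members of a pair is handled by Proposition \ref{prop.fe}.

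It remains to permute the pairs. Let $\Sigma_1,\Sigma_2$ be the products of the $\Delta_i[\lambda_i]$ in two orders. Let $\bp_1,\bp_2$ be the corresponding paired orderings, and $N:\Sigma_1\to\Sigma_2$ the normalized operator. By \eqref{eq.funct} and continuation in $\lambda$,
$$J_{\Sigma_2}(0)\circ(N\times1)=J_{\Sigma_1}(0)\circ(1\times{}^tN)\quad\text{on }\Sigma_1\times\Sigma_2^\vee.$$
Divide by $\Lambda_{\Sigma_1}(0)=\Lambda_{\Sigma_2}(0)$, and apply \eqref{eq.mult} and (N1). We find $B_{\bp_2}N(\bp_2|\ba)\sim B_{\bp_1}N(\bp_1|\ba)$ for $\ba=(\Sigma_1,\Sigma_2^\vee)$.
\end{proof}

From now on $\ba$ is dominant at $\lambda=0$. By (N2), every $N(\bb|\ba)$ is holomorphic near $\lambda=0$. The singularities of $B_\bp$ lie on hyperplanes $\lambda_i=\text{const}$. So we may restrict $\CJ_\ba$ to the line $\lambda=(s,\dots,s)$. We denote the restriction by $\CJ_\ba(s)$.

\begin{lem}\label{lem.pull}
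If $\pi$ is unitary, then $\ord J^\natural_\pi=\ord\CJ_\ba$.
\end{lem}

\begin{proof}
We may number the $\Delta_i$ in the order induced by $\ba$. Let $\Sigma'$ be the product of the $\Delta_i^\vee$ in the order induced by $\ba$. It is a standard module for $\pi^\vee$. Let $p:\Sigma\to\pi$ be the quotient map. By (N2), the normalized operator $N_0:\Sigma'\to\Sigma^\vee$ has image $\pi^\vee$, embedded in $\Sigma^\vee$ by ${}^tp$. Define
$$A(s)=(p\times N_0)\circ N\big((\Sigma,\Sigma')\,|\,\ba\big):\ I(\ba)\longrightarrow\pi[s]\times\pi^\vee[-s].$$
This family is holomorphic at $0$. Since $\Lambda_\pi=\Lambda_\Sigma$, formulas \eqref{eq.funct} and \eqref{eq.mult}, together with (N1), give
$$J^\natural_\pi(s)\circ A(s)\sim\CJ_\ba(s).$$

Embed $\pi$ in the product of the $\Delta_i$ in reverse order, and embed $\pi^\vee$ in $\Sigma^\vee$. Then $A(0)$ becomes a nonzero multiple of an operator $N(\bb|\ba)$ at $\lambda=0$. This operator is nonzero because $\ba$ is dominant. Since $\pi$ is unitary, $\pi\times\pi^\vee$ is irreducible. So $A(0)$ is surjective.

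On each $K$-isotypic subspace, which is finite-dimensional, $A(s)$ therefore has a right inverse that is holomorphic near $0$. Hence composition with $A(s)$ does not change the order at $0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.order}}

Take $t$ so that Proposition \ref{prop.ds} applies to every $\delta_i$ with $e_i=0$. By Lemma \ref{lem.pull}, we must show that $\ord\CJ_\ba=-a(\pi)$ for one dominant $\ba$.

\paragraph{First part of the proof}
From each pair with $e_i\neq0$, choose the member with positive exponent. Let $\Sigma_+$ be the product of these members in dominant order. It is a representation of some $G_{n_+}$. Let $\Sigma_-$ be the product of their duals in dominant order. Let $\Pi$ be the product of the pairs $\delta_i[s]\times\delta_i^\vee[-s]$ with $e_i=0$. Then $\ba=(\Sigma_+,\Pi,\Sigma_-)$ is dominant at $s=0$.

On $\Pi$ we have the form
$$B_0(s)=C\Big(\bigotimes_{e_i=0}J^\natural_{\delta_i}(s)\Big).$$
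By Proposition \ref{prop.ds}, its order is $-a(\pi)$. Let $\ell\neq0$ be its leading coefficient. If $n_+=0$, the proof is complete.

Otherwise, use Lemma \ref{lem.weyl} to choose $\bp$ as follows. The pairs coming from $\Sigma_+$ stand first, in the order of $\Sigma_+$, and each begins with its positive member. By \eqref{eq.mult} and (N1),
$$\CJ_\ba(s)\sim C\big(J^\natural_{\Sigma_+}(0)\otimes B_0(s)\big)\circ(1\times N_+\times1)\circ N_1.$$
Here the factors of $\Sigma_\pm$ carry their twists by $s$ or $-s$, and the normalized operators are
$$N_1:\Sigma_+\times\Pi\times\Sigma_-\to\Sigma_+\times\Sigma_-\times\Pi,\qquad N_+:\Sigma_-\to\Sigma_+^\vee.$$
The exponents of $\Sigma_+$ are strictly positive. By (N2), \eqref{eq.mult} and Proposition \ref{prop.ds}, every term except $B_0$ is therefore holomorphic at $s=0$. For the same reason, the normalizing factors of $J_{\Sigma_+}$ and $N_1$ are finite and nonzero there.

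Thus $\CJ_\ba(s)=O(s^{a(\pi)})$. The coefficient of $s^{a(\pi)}$ is a nonzero multiple of
$$\CL=C\big(J_{\Sigma_+}(0)\otimes\ell\big)\circ(1\times N_+\times1)\circ M_1.$$
Here $M_1$ is the standard operator underlying $N_1$, and everything is taken at $s=0$.

\paragraph{Second part of the proof}
It remains to show that $\CL\neq0$. Twist $\Sigma_+$ by $z$ and $\Sigma_-$ by $-z$, keeping $\Pi$ and $\ell$ fixed. We obtain a meromorphic family $\CL(z)$, holomorphic at $0$, with $\CL(0)=\CL$.

View a section $f$ of $\Sigma_+[z]\times\Pi\times\Sigma_-[-z]$ as a section of a bundle on the variety of flags $W_1\subset W_2\subset V$ with $\dim W_1=\dim V/W_2=n_+$. For $\Re z$ large, $\CL(z)(f)$ is an iterated integral over the following data.
\begin{itemize}
\item The form $C$ integrates over the graded subspaces $X=X^+\oplus X^-$ with $\dim X^\pm=n_+$.
\item The form $J_{\Sigma_+}$ integrates over the graphs $W_1\subset X$ of isomorphisms $X^+\to X^-$.
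\item The operator $M_1$ integrates over the subspaces $W_2\supset W_1$ of codimension $n_+$ with $W_2\cap X=W_1$.
\end{itemize}
The space $X$ is the sum of the projections of $W_1$ to $V^+$ and $V^-$. So the triple is determined by the flag $(W_1,W_2)$, and the space of triples is an open subset of the flag variety. If $f$ has compact support in this subset, the integral is entire in $z$. It therefore computes $\CL(f)$ at $z=0$.

At the base point, the integrand is obtained by applying to the value of $f$ the linear form
$$v_+\otimes v_0\otimes v_-\longmapsto\pair{v_+,N_+v_-}\,\ell(v_0).$$
This form is nonzero, because $\ell\neq0$ and, by (N2), $N_+\neq0$. Choose a smooth section on which the integrand does not vanish at the base point. Multiply it by a non-negative smooth function that is positive at that point and has sufficiently small support. The integral of the resulting section is nonzero.

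Hence $\CL\neq0$ and $\ord\CJ_\ba=-a(\pi)$. This proves Theorem \ref{thm.order}. \qed

\end{document}
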